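\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\1{{\bf 1}}
\def\cut{{\rm cut}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[The Tao-Ziegler theorem for Piatetski-Shapiro primes]{The Tao-Ziegler theorem for Piatetski-Shapiro primes in the optimal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\ldots,P_m\in\Z[y]$ have degree at most $k$ and no constant term. We prove that if
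$$
1-\frac1{2k^2}<\gamma<1,
$$
then every set of primes of the form $[n^{\frac1\gamma}]$ having positive upper density with respect to $x^\gamma/\log x$ contains infinitely many progressions $a+P_1(d),\ldots,a+P_m(d)$ with $d\geq1$. For each $k\geq 1$ this range is best possible.
\end{abstract}
\maketitle

\section{Introduction}

Green and Tao \cite{GT08} proved that a set of primes with positive relative upper density contains non-trivial arithmetic progressions of every length. Building on the polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{BL96}, Tao and Ziegler \cite{TZ08} showed that such a set also contains the {\it polynomial progressions}
$$
a+P_1(d),\ \ldots,\ a+P_m(d),
$$
where $P_1,\ldots,P_m\in\Z[y]$ are any polynomials vanishing at $0$.

The Piatetski-Shapiro primes form a much thinner set. For $0<\gamma<1$, write
$$
\N^{\frac1\gamma}:=\big\{[n^{\frac1\gamma}]:\,n\in\N\big\},\qquad
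\cP_\gamma:=\{p\text{ prime}:\,p\in\N^{\frac1\gamma}\}.
$$
We call a set $\cA\subseteq\cP_\gamma$ {\it dense} if
$$
\limsup_{x\to+\infty}\frac{|\cA\cap[1,x]|}{x^\gamma(\log x)^{-1}}>0.
$$
The set $\cP_\gamma$ itself is dense for $\gamma>11/12$ by Piatetski-Shapiro \cite{PS53}, and for $\gamma>205/243$ by Rivat and Wu \cite{RW01}. It is also dense for almost every $\gamma\in(0,1)$. This goes back to Deshouillers \cite{De76}; see Remark \ref{ae}.

Additive problems in $\cP_\gamma$ were taken up by Balog and Friedlander \cite{BF92}, and Mirek \cite{Mi15} found three-term progressions in its dense subsets for $\gamma>71/72$. Li and Pan \cite{LP19} proved that dense subsets of $\cP_\gamma$ contain $m$-term arithmetic progressions when
$$
1-2^{-2^{m^24^m}}<\gamma<1.
$$
Recently Shao and Sun \cite{SS26} obtained $m$-term progressions in $\cP_\gamma$ for $\gamma>1-2^{-Cm}$, with an absolute constant $C$. For the integers $\N^{\frac1\gamma}$, arbitrarily long progressions are known for all $\gamma>1/2$, by Frantzikinakis and Wierdl \cite{FW09} and Saito and Yoshida \cite{SY19}. Mousavi \cite{Mo26} studied polynomial progressions in dense sets of integers with $d+1\in\cP_\gamma$, but we know of no earlier Tao-Ziegler theorem in which the terms themselves lie in $\cP_\gamma$.

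One is led to ask for which $\gamma$ the theorems of Green-Tao and Tao-Ziegler hold in $\cP_\gamma$. The answer depends on the degree of the progressions, and not on their length.

\begin{theorem}\label{main}
Let $k\geq1$, and let $P_1,\ldots,P_m\in\Z[y]$ be distinct polynomials of degree at most $k$ with $P_i(0)=0$. Suppose that
\begin{equation}\label{range}
1-\frac1{2k^2}<\gamma<1
\end{equation}
and that $\cA\subseteq\cP_\gamma$ is dense. Then for every $\epsilon>0$ there are infinitely many pairs $(a,d)$ with $1\leq d\leq a^{k(1-\gamma)+\epsilon}$ such that $a+P_1(d),\ldots,a+P_m(d)$ are distinct elements of $\cA$.
\end{theorem}

In the opposite direction, consider the progressions
$$
\Pi_k(a,d):=\big\{a+c_1d+\cdots+c_kd^k:\,c_1,\ldots,c_k\in\{0,1,2\}\big\},\qquad d\geq1.
$$

\begin{theorem}\label{sharp}
Let $k\geq 1$ and $0<\gamma\leq1-1/(2k^2)$. Then every dense subset of $\cP_\gamma$ has a dense subset containing no $\Pi_k(a,d)$.
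\end{theorem}

So whenever $\cP_\gamma$ is dense, the Tao-Ziegler theorem for degree $k$ holds in $\cP_\gamma$ if and only if (\ref{range}) holds. For $k=1$, the theorem of Li and Pan is valid for all $m$ when $\gamma>1/2$. For $\gamma\leq1/2$ it is either vacuous or false already for $m=3$, and it is false for almost all such $\gamma$. For $k\geq2$ the thresholds $7/8,17/18,\ldots$ exceed $205/243$, so the transition occurs where $\cP_\gamma$ is known to be dense.

We do not enlarge the range in which $\cP_\gamma$ is known to be dense. Thus for $1/2<\gamma\leq205/243$ we obtain arbitrarily long arithmetic progressions in $\cP_\gamma$ itself only for almost every $\gamma$. Also, Theorem \ref{sharp} concerns subsets, and does not say that $\cP_\gamma$ itself avoids $\Pi_k(a,d)$.

Here is the strategy. The arguments of \cite{LP19,SS26} treat $\N^{\frac1\gamma}$ as a pseudorandom set. Like \cite{FW09,SY19}, we use instead that it is locally linear: on an interval of length $x^{1/2}$ near $x$ it resembles a Bohr set with frequency $\alpha=\gamma x^{\gamma-1}$ and width $x^{\gamma-1}$. For most $x$ there is a $q$ of size about $x^{k(1-\gamma)}$ for which $\|q\alpha\|,\ldots,\|q^k\alpha\|$ are smaller than this width. Condition (\ref{range}) says that $q^k<x^{1/2}$. Hence $\cA$ contains many primes from a generalized progression with differences $q,\ldots,q^k$, and we prove a transference principle there. For Theorem \ref{sharp} we must also control progressions much wider than $x^{1/2}$. We show that they are rare enough to be deleted.

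Sections 2 and 3 contain the transference principle and the pseudorandom measure, and Theorem \ref{main} is proved in Section 4. Section 5 collects three auxiliary lemmas. In Section 6 we bound the number of polynomial progressions in $\N^{\frac1\gamma}$, and in Section 7 we prove Theorem \ref{sharp}.

Throughout, $X$ is a large parameter and
$$
\delta=1-\gamma,\qquad c=1/\gamma,\qquad H=X^{\delta}.
$$
We write $e(\theta)=\exp(2\pi\sqrt{-1}\theta)$, $\|\theta\|$ for the distance to $\Z$, $\E$ for an average, $\phi$ for Euler's function and $\log_j$ for the iterated logarithm. The elements $a\asymp X$ of $\N^{\frac1\gamma}$ satisfy $\|a^\gamma\|\ll1/H$, and their gaps are $\asymp H$. Implied constants may depend on all fixed data. We use \cite{FI10} for standard sieve results and \cite{GK91} for the estimates of van der Corput and Kusmin-Landau.

\section{Transference Principle}

We may assume $m\geq2$. Write $P_i(y)=c_{i1}y+\cdots+c_{ik}y^k$, and put
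$$
\vec P_i(y)=(c_{i1}y,\ldots,c_{ik}y^k),\qquad C_1=10\max|c_{ij}|.
$$
Let $M$ be a large integer, choose primes $N_j\in[C_1M^j,2C_1M^j]$, and let $G=\Z_{N_1}\times\cdots\times\Z_{N_k}$. For real functions on $G$, define $\langle f,g\rangle=\E fg$ and
\begin{align*}
\Lambda(f_1,\ldots,f_m)&=\E_{x\in G}\,\E_{1\leq y\leq M}\prod_{i=1}^mf_i\big(x+\vec P_i(y)\big),\\
\cD_i(f_1,\ldots,f_m)(x)&=\E_{1\leq y\leq M}\prod_{j\neq i}f_j\big(x+\vec P_j(y)-\vec P_i(y)\big).
\end{align*}
We call the $\cD_i$ {\it dual functions}; note that $\Lambda=\langle f_i,\cD_i\rangle$. We abbreviate $\Lambda(f,\ldots,f)$ to $\Lambda(f)$.

\begin{lemma}\label{BL}
If $g:G\to[0,1]$ and $\E g\geq\kappa>0$, then $\Lambda(g)\gg_\kappa1$ for large $M$.
\end{lemma}
\begin{proof}
By the multidimensional theorem of \cite{BL96}, there is $M_0$ such that each subset of $[1,M_0]^k$ of density at least $\kappa/4$ contains $\vec n+\vec P_1(y),\ldots,\vec n+\vec P_m(y)$ for some $\vec n$ and some $1\leq y\leq M_0$. Fix $r\leq M/M_0$. For a proportion at least $\kappa/4$ of $x\in G$, this applies to the set of $\vec n$ with $g(x+(rn_1,\ldots,r^kn_k))\geq\kappa/2$. Hence $\sum_{y\leq M_0}\E_x\prod_ig(x+\vec P_i(ry))\gg_\kappa1$. Now sum over $r$.
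\end{proof}

The box norm along $G_1,\ldots,G_t\subseteq G$ is given by
$$
\|F\|_\Box^{2^t}=\E_{x\in G}\,\E_{h_1,\ldots,h_t}\prod_{\omega\in\{0,1\}^t}F(x+\omega_1h_1+\cdots+\omega_th_t),
$$
where $h_i$ is the difference of two independent uniform elements of $G_i$. From now on, $G_1,\ldots,G_t$ are the $k$ coordinate subgroups of $G$, each repeated a large fixed number of times.

\begin{lemma}\label{KKL}
There is $\sigma>0$ such that $|\Lambda(f_1,\ldots,f_m)|\ll\min_i\|f_i\|_\Box^\sigma+M^{-\sigma}$ whenever all $|f_i|\leq1$.
\end{lemma}
\begin{proof}
Let $d_{ij}$ and $\vec\beta_{ij}$ be the degree and the leading coefficient of $\vec P_i-\vec P_j$. Kravitz, Kuca and Leng \cite[Theorem 1.6]{KKL} proved the following, with $C$ and $t_0$ depending only on the polynomials. Let $F_1,\ldots,F_m$ be $1$-bounded and supported on $[1,N]^k$, where $N\geq CM^k$ and $M\geq C\beta^{-C}$. If
$$
\Big|\sum_{x\in\Z^k}\E_{y\leq M}\prod_iF_i\big(x+\vec P_i(y)\big)\Big|\geq\beta N^k,
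$$
then each $F_i$ has box norm at least $\beta^C/C$ along the progressions $\vec\beta_{ij}\cdot[-M^{d_{ij}},M^{d_{ij}}]$, $j\neq i$, each repeated $t_0$ times. Here $\E_x$ is read as $N^{-k}\sum_x$.

Apply this to the periodic lifts of the $f_i$ and let $N\to\infty$. Since $\vec\beta_{ij}$ is a non-zero multiple of the $d_{ij}$-th unit vector, each progression maps injectively onto a positive proportion of a coordinate subgroup. By the Cauchy-Schwarz inequality, appending subgroups to the list does not decrease the box norm. Replacing a progression by its subgroup then costs only a constant factor, because the average over the remaining variables is non-negative for each fixed $h_i$.
\end{proof}

We also use a cut norm, as in Zhao \cite{Zh14}. Let $\cC$ be the set of functions
$$
\varphi(x)=\E_{\vec h\in G_1\times\cdots\times G_t}\prod_{i=1}^tb_i(x-h_1-\cdots-h_t,\vec h),
$$
where $|b_i|\leq1$ and $b_i(u,\vec h)$ is independent of $h_i$. Put $\|F\|_\cut=\sup_{\varphi\in\cC}|\langle F,\varphi\rangle|$. Then
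\begin{equation}\label{cut}
\begin{gathered}
\|F\|_\cut\leq\|F\|_\Box,\qquad \|F\|_\Box^{2^t}\leq\|F\|_\cut\ \text{ if }|F|\leq1,\\
\|F\varphi\|_\cut\leq\|F\|_\cut\ \text{ if }\varphi\in\cC.
\end{gathered}
\end{equation}
The first inequality follows from $t$ applications of Cauchy-Schwarz. For the second, note that every factor with $\omega\neq(1,\ldots,1)$ in the box norm omits some $h_i$. For the third, multiply two elements of $\cC$ and fix the difference of their variables $\vec h$. This writes the product as an average of elements of $\cC$.

We say that $\nu$ obeys the {\it shift condition} if, for every fixed $J$ and uniformly in distinct $h_1,\ldots,h_J\in G$,
$$
\E_{x\in G}\,\nu(x+h_1)\cdots\nu(x+h_J)=1+o(1)\qquad(M\to\infty).
$$
The next proof adapts the dense model argument of \cite{Go10,RTTV}, with dual functions as the test functions, as in \cite{CG16}.

\begin{proposition}\label{transfer}
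Let $T\to\infty$ with $T=M^{o(1)}$. Suppose that $\nu,\nu':G\to[0,T]$, that $\nu'$ obeys the shift condition, and that $\|\nu-\nu'\|_\cut\ll_AT^{-A}$ for every $A$. Then for every $0\leq f\leq\nu$ there is $0\leq g\leq\nu'$ with
$$
\E g=\E f+o(1),\qquad\Lambda(g)=\Lambda(f)+o(1).
$$
\end{proposition}
\begin{proof}
Call $F$ {\it negligible} if $|F|\leq T^{O(1)}$ and $\|F\|_\cut\ll_AT^{-A}$ for all $A$. By Lemma \ref{KKL} and (\ref{cut}), we have $\Lambda\ll_AT^{-A}$ if one argument is negligible and the others are bounded by $T^{O(1)}$. Let $F$ be negligible and let $\cD=\cD_i(f_1,\ldots,f_m)$ with $|f_j|\leq T$. For $\varphi\in\cC$,
$$
\langle F\cD,\varphi\rangle=\Lambda(f_1,\ldots,f_{i-1},F\varphi,f_{i+1},\ldots,f_m),
$$
and $F\varphi$ is negligible. So $F\cD$ is negligible. By induction, uniformly for any fixed number $K$ of such dual functions,
\begin{equation}\label{products}
\langle\nu-\nu',\cD^{(1)}\cdots\cD^{(K)}\rangle=o(1).
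\end{equation}

Put $\mu=(\nu+\nu')/2$, $\Phi_i=\cD_i(\mu,\ldots,\mu)$ and $\Phi_i'=\cD_i(\nu',\ldots,\nu')$. Testing $\Phi_i-\Phi_i'$ against its sign and telescoping, we get $\E|\Phi_i-\Phi_i'|\ll_AT^{-A}$. Hence for every fixed $K\geq0$,
$$
\E\,\mu\Phi_i^K=\E\,\nu'(\Phi_i')^K+o(1)=1+o(1).
$$
The last step uses the shift condition. Indeed, the shifts $0$ and $\vec P_j(y_r)-\vec P_i(y_r)$, with $j\neq i$ and $r\leq K$, are distinct in $G$ for all but a proportion $O(1/M)$ of $(y_1,\ldots,y_K)$. It follows that
\begin{equation}\label{moments}
\E\,\mu(\Phi_i-1)^{K}=o(1)\qquad(K\geq1).
\end{equation}

Let $\cK$ be the convex hull of $\pm1$ and all $\cD_i(f_1,\ldots,f_m)$ with $|f_j|\leq\mu$. It is compact and symmetric. Fix $\epsilon>0$ and a polynomial $p$ with $|p(z)-z_+|\leq\epsilon$ on $[-2,2]$, where $z_+=\max(z,0)$. Every $\varphi\in\cK$ satisfies $|\varphi|\leq\max(1,\Phi_1,\ldots,\Phi_m)$. So for an even $K>\deg p$,
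$$
|p(\varphi)-\varphi_+|\leq\epsilon+O_\epsilon\Big(\sum_i(\Phi_i-1)^K\Big).
$$
As $\epsilon$ is arbitrary, (\ref{products}) and (\ref{moments}) give $\langle\nu-\nu',\varphi_+\rangle=o(1)$ uniformly on $\cK$. By the minimax theorem,
$$
\min_{0\leq g\leq\nu'}\max_{\varphi\in\cK}\langle f-g,\varphi\rangle
=\max_{\varphi\in\cK}\big(\langle f,\varphi\rangle-\langle\nu',\varphi_+\rangle\big)\leq\max_{\varphi\in\cK}\langle\nu-\nu',\varphi_+\rangle=o(1).
$$
Take a minimizing $g$. Then $\E g=\E f+o(1)$. Since $f,g\leq2\mu$, the difference $\Lambda(f)-\Lambda(g)$ telescopes into $m$ terms $2^{m-1}\langle f-g,\varphi\rangle$ with $\varphi\in\cK$, and so it is $o(1)$.
\end{proof}

\section{Pseudorandom Measure}

Fix a small $\epsilon_1>0$, and let
$$
M=[X^{\epsilon_1}],\qquad w=\epsilon_1\log X,\qquad W=\prod_{p\leq w}p=X^{\epsilon_1+o(1)}.
$$
A modulus of this size was used by Helfgott and de Roton \cite{HR11}. Identify $G$ with the box $\cB=\prod_j[0,N_j)$ in $\Z^k$, and let $\cB'=\prod_j[N_j/3,2N_j/3]$.

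\begin{proposition}\label{gap}
Fix $\kappa>0$ and let $X$ be large. Let $q$ be a multiple of $W$ with $N_k<q\leq X^{1/2}$, and suppose that
$$
L(\vec n)=a_0+n_1q+\cdots+n_kq^k
$$
maps $\cB$ into $[X/2,3X]$. Let $\cA$ be a set of primes with
\begin{equation}\label{density}
|\{\vec n\in\cB':\,L(\vec n)\in\cA\}|\geq\kappa\cdot\frac W{\phi(W)}\cdot\frac{|\cB|}{\log X}.
\end{equation}
Then $\cA$ contains $a+P_1(qy),\ldots,a+P_m(qy)$ for some $a\in L(\cB)$ and $1\leq y\leq M$.
\end{proposition}

The hypotheses imply that $L$ is injective on $\cB$ and that $(a_0,q)=1$. Through $L$ we regard functions on $\Z$ as functions on $G$. We pass from the primes to a bounded function in two steps, by way of a Cram\'er model (compare \cite{TT}). Let
$$
\varpi=\log_4X,\qquad T_1=(\log X)^\varpi,\qquad T_2=\varpi^3,\qquad z=T_1^{\varpi},\qquad R=M^{2^{-t-2}},
$$
and define
$$
\nu_1(n)=\prod_{p\leq z,\ p\nmid q}\frac{\1_{p\nmid n}}{1-1/p},\qquad
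\theta(n)=\cG\Big(\sum_{d\mid n}\lambda_d\Big)^2.
$$
Here the $\lambda_d$ are Selberg's weights, supported on the squarefree $d\leq R$ coprime to $q$ and to all primes $p\leq z$, and $\cG$ is the sum of $1/\phi(d)$ over these $d$. Thus $\lambda_1=1$, $|\lambda_d|\leq1$, and
\begin{equation}\label{selberg}
\cG\sum_{d,d'}\frac{\lambda_d\lambda_{d'}}{[d,d']}=1,\qquad
\log R\prod_{p\leq z\text{ or }p\mid q}\Big(1-\frac1p\Big)\leq\cG\ll\log X.
\end{equation}
By Mertens' theorem $\nu_1\ll\varpi^2$, so $\nu_1\leq T_2$. Every integer $1\leq\Delta\leq X^{O(1)}$ satisfies
\begin{equation}\label{fewprimes}
\sum_{p\mid\Delta,\ p>w}\frac1p\ll\frac{\log X}{w\log w}\ll\frac1{\log_2X}.
\end{equation}
Hence for primes $n\geq X/2$,
\begin{equation}\label{majorant}
\nu_1(n)\theta(n)\geq\frac{\phi(q)}q\log R\gg\frac{\phi(W)}W\log X.
\end{equation}

\begin{lemma}\label{correlation}
Fix $J$. Let $b_1,\ldots,b_J=O(X)$ be distinct integers, let $I\subseteq[0,N_1)$ be an interval, and let $S\subseteq\{1,\ldots,J\}$ with $|S|\leq2^t$. Then
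$$
\sum_{n\in I}\prod_{j=1}^J\nu_1(qn+b_j)\prod_{j\in S}\theta(qn+b_j)=\mathfrak S|I|+O(Mz^{-1/2}),
$$
where $\mathfrak S=1+O(1/\log_2X)$ does not depend on $S$.
\end{lemma}
\begin{proof}
Let $\Delta=\prod_{i<j}|b_i-b_j|$, let $\rho_p$ be the number of classes modulo $p$ occupied by the $b_j$, and put
$$
\mathfrak S=\prod_{p\leq z,\ p\nmid q}\Big(1-\frac{\rho_p}p\Big)\Big(1-\frac1p\Big)^{-J}.
$$
Only primes $p>w$ occur. The factors are $1+O(p^{-2})$ for $p\nmid\Delta$ and $1+O(p^{-1})$ otherwise, so the estimate for $\mathfrak S$ follows from (\ref{fewprimes}).

Expand the factors $\theta$. There are at most $M^{1/2}$ terms. In each of them, the conditions $D_j:=[d_j,d_j']\mid qn+b_j$ are either incompatible or define one class modulo the least common multiple $D$ of the $D_j$. Apply the fundamental lemma of the sieve in this class, with level $M^{1/4}$. The relative error is $O(\exp(-\log M/4\log z))=O(1/z)$, and the remainder is $O(M^{1/3})$. So our sum equals
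$$
\mathfrak S|I|\Theta+O\big(M(\log X)^{O(1)}/z\big),\qquad
\Theta=\cG^{|S|}\sum_{\text{compatible}}\frac1D\prod_{j\in S}\lambda_{d_j}\lambda_{d_j'}.
$$
Compare $\Theta$ with the $|S|$-th power of the identity in (\ref{selberg}). The terms with pairwise coprime $D_j$ agree. In any other term, some prime $p>z$ divides two of the $D_j$, and compatibility forces $p\mid\Delta$. Therefore
$$
|\Theta-1|\ll(\log X)^{O(1)}\Big(\sum_{p>z}\frac1{p^2}+\sum_{p>z,\ p\mid\Delta}\frac1p\Big)\ll z^{-1/2}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
Let $h_1,\ldots,h_J\in G$ be distinct, and fix the last $k-1$ coordinates of $x\in G$. The range of $x_1$ splits into at most $J+1$ intervals, on each of which $L(x+h_j)=qx_1+b_j$ with distinct $b_j$. So by Lemma \ref{correlation}, $\nu_1$ obeys the shift condition.

Now expand the box norms of $\nu_1-1$ and $\nu_1(\theta-1)$. Cubes with two equal vertices contribute $O(M^{-1+o(1)})$, by the divisor bound. For the other cubes the main terms in Lemma \ref{correlation} cancel. Thus
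\begin{equation}\label{norms}
\|\nu_1-1\|_\Box^{2^t}\ll1/\log_2X,\qquad\|\nu_1\theta-\nu_1\|_\Box^{2^t}\ll z^{-1/2}.
\end{equation}
Our pseudorandom measure is
$$
\nu=\min(\nu_1\theta,T_1).
$$
We have $\theta\leq\cG\tau^2$, where $\tau$ is the divisor function. By Shiu's theorem \cite{Sh80}, each fixed power of $\tau$ has mean $(\log X)^{O(1)}$ on a reduced progression of at least $X^{\epsilon_1}$ terms in $[X/2,3X]$. Hence for every $A$,
$$
\E|\nu_1\theta-\nu|\leq T_1^{-A-1}\,\E(\nu_1\theta)^{A+2}\ll_AT_1^{-A}.
$$
Together with (\ref{cut}) and (\ref{norms}), this gives $\|\nu-\nu_1\|_\cut\ll_AT_1^{-A}$ and $\|\nu_1-1\|_\cut\ll_AT_2^{-A}$.

Let $f$ equal $c_0\phi(W)W^{-1}\log X$ on the set in (\ref{density}), and $0$ elsewhere. By (\ref{majorant}), $f\leq\nu$ for a small constant $c_0>0$, and $\E f\geq c_0\kappa$. Apply Proposition \ref{transfer} first to $(\nu,\nu_1,T_1)$ and then to $(\nu_1,1,T_2)$. With Lemma \ref{BL} we obtain $\Lambda(f)\gg1$. So for some $x\in\cB$ and $y\leq M$, all $x+\vec P_i(y)$ lie in the support of $f$. No wrap-around occurs, because this support lies in $\cB'$ and $|c_{ij}y^j|\leq N_j/10$. Finally, $L(x+\vec P_i(y))=L(x)+P_i(qy)$.
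\end{proof}

\section{Proof of Theorem \ref{main}}

Since $k^2\delta<1/2$, we may fix an arbitrarily small $\epsilon\in(0,\delta/2)$ with $k^2\delta+(k^2+k+2)\epsilon<1/2$. Put
$$
E=HX^\epsilon,\qquad Q=[E^kX^\epsilon],
$$
and take $\epsilon_1=\epsilon/(3k)$ in Section 3. Then
\begin{equation}\label{sizes}
\sum_{j=1}^kN_jW^j\leq X^\epsilon,\qquad X^\epsilon(2Q)^k\leq X^{1/2}.
\end{equation}

\begin{lemma}\label{dioph}
For all $\alpha\in[0,1/H]$ outside a set of measure $O(X^{-\epsilon/2}/H)$, there is $1\leq q\leq2Q$ with $\|q^j\alpha\|\leq1/E$ for $1\leq j\leq k$.
\end{lemma}
\begin{proof}
For $k=1$ use Dirichlet's theorem. Let $k\geq2$. Fix a smooth $\psi\geq0$ supported on $[-1,1]$ with integral $1$, and put $\psi_E(u)=E\sum_{n\in\Z}\psi(E(u+n))$. It suffices to prove that
$$
Z(\alpha)=\frac1Q\sum_{Q<q\leq2Q}\prod_{j=1}^k\psi_E(q^j\alpha)
$$
is non-zero outside a set of the stated measure. Truncate the Fourier series of $\psi_E$ at $B=EX^{\epsilon/(4k)}$, with error $O_A(X^{-A})$. Majorize $\1_{[0,1/H]}$ by a function whose Fourier transform is $O(1/H)$ and supported on $[-H,H]$. This gives
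\begin{equation}\label{variance}
H\int_0^{1/H}|Z(\alpha)-1|^2\,d\alpha\ll\frac1X+\frac1{Q^2}\sum_{Q<q,q'\leq2Q}n(q,q'),
\end{equation}
where $n(q,q')$ counts the non-zero integer solutions of
$$
\Big|\sum_{j=1}^k(h_jq^j-h_j'q'^j)\Big|\leq H,\qquad|h_j|,|h_j'|\leq B.
$$
If two solutions agree at all indices above $j$, then the difference $(h,h')$ of their $j$-th entries satisfies
\begin{equation}\label{strip}
|h|,|h'|\leq2B,\qquad|h(q/q')^j-h'|\leq CB/Q
\end{equation}
for a constant $C$. Let $r_j$ be the number of solutions of (\ref{strip}). Then
$$
n(q,q')\leq r_1\cdots r_k-1\leq\sum_{j:\,r_j>1}r_j^k.
$$

Two solutions of (\ref{strip}) have determinant $O(B^2/Q)=o(1)$, so all solutions are multiples of one vector $(b,b')$. If $r_j\geq2V+1$ with $V\geq1$, we may take
$$
1\leq b\leq2B/V,\qquad b'\asymp b,\qquad|(q/q')^j-b'/b|\ll B/(QVb).
$$
For given $q',b,b'$ there are $O(B/(Vb))$ such $q$. Hence $r_j\geq2V+1$ for only $O(QB^2/V^2)$ pairs $(q,q')$. Summing over dyadic $V\leq2B$ gives $\sum n(q,q')\ll QB^k\log B$. So (\ref{variance}) is $O(X^{-\epsilon/2})$, and the lemma follows.
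\end{proof}

Choose a large $X$ with $|\cA\cap[X,2X]|\gg X^\gamma/\log X$, and cut $[X,2X]$ into intervals $I$ of length $\asymp X^{1/2}$. Call $I$ {\it good} if the conclusion of Lemma \ref{dioph} holds for $\alpha_I=\gamma x^{\gamma-1}$ with some $x\in I$, and let $q_I$ be the resulting integer. Since $\alpha_I\asymp1/H$, we have $q_I\gg H$. There are $O(X^{1/2-\epsilon/2})$ other intervals, and they contain $O(X^{\gamma-\epsilon/2})$ elements of $\cA$. So for some $b_0$, the set $\cA_0$ of elements of $\cA$ that lie in good intervals and are congruent to $b_0$ modulo $W$ satisfies
$$
|\cA_0|\gg\frac{X^\gamma}{\phi(W)\log X}.
$$

For good $I$ put $L_I(\vec n)=\sum_jn_j(Wq_I)^j$. Then
\begin{equation}\label{average}
\sum_{I\text{ good}}\ \sum_{a_0\in\Z}|\{\vec n\in\cB':\,a_0+L_I(\vec n)\in\cA_0\cap I\}|=|\cB'|\cdot|\cA_0|.
\end{equation}
Suppose that $a=a_0+L_I(\vec n)\in\cA_0\cap I$. By (\ref{sizes}), $0\leq L_I(\vec n)\leq X^{1/2}$ and $\|L_I(\vec n)\alpha_I\|\leq1/H$. By the mean value theorem,
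$$
a_0^\gamma=a^\gamma-L_I(\vec n)\alpha_I+O(1/H).
$$
So $\|a_0^\gamma\|\ll1/H$, that is, $a_0=l^c+O(1)$ for an integer $l\asymp X^\gamma$. Also $a_0\equiv b_0\pmod W$, whence $\|(l^c-b_0)/W\|\ll1/W$. By the Fej\'er kernel and the second derivative test, the number of such $l$ is
$$
\ll\frac{X^\gamma}W+\max_{1\leq h\leq W}\Big|\sum_{l\asymp X^\gamma}e\Big(\frac{hl^c}W\Big)\Big|
\ll\frac{X^\gamma}W+X^{1/2}+W^{1/2}X^{\gamma-1/2}\ll\frac{X^\gamma}W.
$$
Each $a_0$ occurs with $O(1)$ intervals $I$. So (\ref{average}) has $O(X^\gamma/W)$ non-zero terms, and one of them is $\gg|\cB|W/(\phi(W)\log X)$.

Proposition \ref{gap}, with $q=Wq_I$, now gives $a+P_1(d),\ldots,a+P_m(d)\in\cA$, where $a\asymp X$ and $W\leq d\ll X^{k\delta+(k+2)\epsilon}$. The terms are distinct because $d$ is large. Since $X$ is arbitrarily large and $\epsilon$ is arbitrarily small, Theorem \ref{main} follows.\qed

\section{Three auxiliary lemmas}

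\begin{lemma}\label{sieve}
Let $\cN\subseteq\N$ be finite and $Z\geq2$. Suppose that
$$
\Big|\sum_{l\in\cN}e(hl^c/r)\Big|\leq|\cN|Z^{-2}\qquad\text{for }1\leq h,r\leq Z^2.
$$
Then $[l^c]$ is a prime exceeding $Z$ for only $O(|\cN|/\log Z)$ elements $l\in\cN$.
\end{lemma}
\begin{proof}
We have $r\mid[l^c]$ exactly when $\{l^c/r\}<1/r$. For $r\leq Z$, the Erd\H os-Tur\'an inequality shows that this happens for $|\cN|(1/r+O(Z^{-2}\log Z))$ elements. Apply Selberg's sieve with level $Z$.
\end{proof}

Let $c\notin\Z$, fix $0<\xi\leq1$, and let $n\leq(\log N)^{O(1)}$. Van der Corput's estimate of order $[c]+2$ verifies the hypothesis for the multiples of $n$ in $[N,(1+\xi)N]$, with $Z$ a small power of $N$ depending only on $c$. So for large $N$,
\begin{equation}\label{BT}
|\{N\leq l\leq(1+\xi)N:\ n\mid l,\ [l^c]\text{ prime}\}|\ll\frac{\xi N}{n\log N}.
\end{equation}
The implied constant is independent of $\xi$, and the estimate is locally uniform in $c$.

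\begin{remark}\label{ae}
Let $\pi_c(N)$ count the $l\in[N,2N]$ with $[l^c]$ prime, and let $[c_1,c_2]\subset(1,\infty)\setminus\Z$. By Mertens' theorem, $[l^c]$ is prime for a set of $c\in[c_1,c_2]$ of measure $\sim\log(c_2/c_1)/\log l$. So (\ref{BT}) and Fatou's lemma give
$$
\int_{c_1}^{c_2}\limsup_{N\to\infty}\frac{\pi_c(N)\log N}N\,dc\geq\int_{c_1}^{c_2}\frac{dc}c.
$$
As the interval is arbitrary, $\cP_\gamma$ is dense for almost every $\gamma$.
\end{remark}

\begin{lemma}\label{VV}
Let $g$ be smooth on $\R$ with $|g''|\asymp1$. For $\vec h\in\Z^3$ with $h_2\neq0$, let $\Delta(\vec h)$ be the absolute value of $h_0+h_1u+h_2g(u)$ at its critical point. Then the number of $\vec h$ with $|h_2|\asymp Q$, $|h_1|\ll Q$ and $\Delta(\vec h)\leq\Delta$ is $O(\Delta Q^2+Q^{1+o(1)})$.
\end{lemma}
\begin{proof}
We have $\Delta(\vec h)=|h_0+h_2g^*(h_1/h_2)|$, where $g^*(\alpha)$ is the critical value of $g(u)+\alpha u$. The function $g^*$ is smooth, with second derivative of size $\asymp1$. For any such function, Vaughan and Velani \cite{VV06}, building on Huxley \cite{Hu94}, proved that $O(\Delta Q^2+Q^{1+o(1)})$ pairs $(a,q)$ with $q\leq Q$ and $a/q$ in a fixed interval satisfy $\|qg^*(a/q)\|\leq\Delta<1/2$. The case $\Delta\geq1/2$ is trivial.
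\end{proof}

The third lemma is needed only for $\gamma<1/2$. Its proof combines determinants in the manner of \cite{BP89,Hu94} with an elementary form of the linearization idea of Dani and Margulis \cite{DM93}.

\begin{lemma}\label{curve}
Let $g$ be analytic near a compact interval $U$, with $g''\neq0$ on $U$. Suppose that $1,u,u^2,g,ug,g^2$ are linearly independent. Let $0<\sigma\leq1/2$, and let $S$ be the set of rational points $(u,y)$ with least common denominator in $[N,2N)$ such that
$$
u\in U,\qquad|y-g(u)|\leq\epsilon:=N^{-2-\sigma}.
$$
Then $|S|\ll N^{1-\eta}$ for some $\eta=\eta(g,\sigma)>0$.
\end{lemma}
\begin{proof}
Let $\cV$ be the span of the six functions. By compactness there is $r\geq2$ such that $\sum_{j\leq r}|\psi^{(j)}(u)|\asymp\sup_U|\psi|$ for all $\psi\in\cV$ and $u\in U$. By Rolle's theorem, a non-zero $\psi\in\cV$ has $O(1)$ zeros in $U$. By Taylor's theorem, $\sup_I|\psi|\asymp\sum_{j\leq r}|I|^j|\psi^{(j)}(u)|$ for all intervals $I\subseteq U$ and $u\in I$. Thus for $j\leq2$ and intervals $J\subseteq I$,
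\begin{equation}\label{remez}
\sup_I|\psi^{(j)}|\ll|I|^{-j}\sup_I|\psi|,\qquad\sup_J|\psi|\gg(|J|/|I|)^r\sup_I|\psi|.
\end{equation}

{\it Lines.} Extend $g$ smoothly to $\R$ with $|g''|\asymp1$. For large $N$, distinct points of $S$ have distinct abscissae. Suppose that a line $h_0+h_1u+h_2y=0$, with $\vec h$ primitive, contains $v\geq3$ points of $S$. Put $h=|h_2|$ and $F(u)=g(u)+(h_0+h_1u)/h_2$. Taking cross products shows that the abscissae are at least $h/(4N^2)$ apart. At least half of them lie on one side of the critical point of $F$. So $|F|\leq\epsilon$ on a subinterval of $U$ of length $\rho\gg vh/N^2$.

Since $|F''|\asymp1$, we have $\rho\ll\epsilon^{1/2}$, and so $vh\ll N^{1-\sigma/2}$. Moreover $|F'|\leq2\epsilon/\rho\ll1/h$ somewhere in that interval. Therefore $|h_1|\ll h$ and $\Delta(\vec h)\ll h(\epsilon+h^{-2})\ll1/h$. By Lemma \ref{VV} and dyadic summation over $h$, all such lines together contain $O(N^{1-\sigma/3})$ points of $S$.

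Let $S'$ be the set of remaining points, so that no three of them are collinear. The integral determinant of three points over an interval of length $c_0/N$ is $O(c_0^3+N^{-\sigma})$, and hence vanishes for small $c_0$. So $S'$ has $O(1+N|J|)$ points over any interval $J$.

{\it Conics.} Put $K=N^{\sigma/20}$ and $\rho=K/N$, so that $\rho^3\leq\epsilon\leq\rho^2$. Split $S'$ into groups of five consecutive points. Only $O(N/K)$ groups span more than $\rho$. Consider any other group, with denominators $n_1,\ldots,n_5$, over an interval $J\subseteq U$ of length $\rho$. Let $Q(u,y)$ be $(n_1\cdots n_5)^2$ times the determinant of the monomials $1,u,y,u^2,uy,y^2$ at these five points and at $(u,y)$. It has integer coefficients, and it is non-zero because no three of the points are collinear. Put
$$
\psi(u)=Q(u,g(u)),\qquad\lambda(u)=Q_y(u,g(u)),\qquad\mu=Q_{yy}.
$$

Fix $u_0\in J$ and use the coordinates $\xi=u-u_0$, $\zeta=y-g(u_0)-g'(u_0)\xi$, which do not change the determinant. At our points, and on the curve over $J$, we have $\xi\ll\rho$ and $\zeta=g''(u_0)\xi^2/2+O(\epsilon)$. A column operation gives
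\begin{equation}\label{psiJ}
\sup_J|\psi|\ll N^{10}\rho^{10}\epsilon=K^{10}\epsilon.
\end{equation}
Also, the coefficient of $\xi^i\zeta^j$ in $Q$ is $O(K^{10}\rho^{2-i-2j})$. So the discriminant of $Q$ is $O(K^{30})$. Computing the same discriminant in the corresponding coordinates at any $u\in U$, we get
\begin{equation}\label{disc}
\det\begin{pmatrix}2\psi&\psi'&\lambda\\ \psi'&\psi''-\lambda g''&\lambda'\\ \lambda&\lambda'&\mu\end{pmatrix}\ll K^{30}.
\end{equation}

Let $I\supseteq J$ be the maximal subinterval of $U$ on which $|\psi|\leq1/(8N^2)$. As $Q$ is integral, $\sup_U|\psi|\gg1$. So $I\neq U$ and $\sup_I|\psi|=1/(8N^2)$. Let $A=\sup_I|\lambda|$. Since $|I|\geq1/N$ and $\lambda''=\mu g''$, (\ref{remez}) gives $\psi^{(j)}\ll N^{j-2}$, $\lambda'\ll NA$ and $\mu\ll N^2A$ on $I$. Thus the determinant in (\ref{disc}) equals $\lambda^3g''+O(A^2+A)$ on $I$, and so $A\ll K^{10}$.

For $(u,y)\in S$ with $u\in I$, it follows that
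$$
|Q(u,y)-\psi(u)|\ll A\epsilon+|\mu|\epsilon^2\ll K^{10}\epsilon.
$$
So $|Q(u,y)|<1/(4N^2)$, which forces $Q(u,y)=0$. Hence $\psi(u)\ll K^{10}\epsilon$. By (\ref{remez}), these $u$ lie in $O(1)$ intervals of length $O(\vartheta|I|)$, where $\vartheta=N^{-\sigma/(2r)}$. By (\ref{psiJ}), also $1/N\leq|J|\ll\vartheta|I|$. So $S'$ has $O(\vartheta N|I|)$ points over $I$.

Finally, choose a subfamily of these intervals $I$ having the same union and covering no point more than twice. We obtain $|S'|\ll N/K+\vartheta N$.
\end{proof}

\section{The number of polynomial progressions}

In this section $k\geq2$ and $1/(2k^2)\leq\delta<1/k$. Fix a sufficiently small $\xi>0$. A pair $(a,d)$ is called a {\it solution} if $\Pi_k(a,d)\subseteq\N^{\frac1\gamma}\cap[X,(1+\xi)X]$.

\begin{proposition}\label{count}
{\rm(i)} For each $d$, those $a$ for which $(a,d)$ is a solution are covered by $O(d^k/H^k)$ intervals of length $\asymp X/d^k$.

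{\rm(ii)} There are $C,\eta>0$ such that only $O(X^{\gamma-\eta})$ solutions have $d>CX^{1/(2k)}$.
\end{proposition}

Let $D$ be a power of $2$, and let $\cN$ be the number of solutions with $D\leq d<2D$. We may assume that $D\gg H$ and $t:=D^k/X\leq\xi$. Put
$$
u_j(x)=(x+d^j)^\gamma-x^\gamma,\qquad v_j(x)=u_j(x+d^k)-u_j(x)\qquad(1\leq j\leq k).
$$
At a solution, all these functions are within $O(1/H)$ of integers. On $[X,2X]$, for $i=0,1,2$,
\begin{equation}\label{derivatives}
|u_j^{(i)}|\asymp\frac{D^j}{HX^i},\qquad|v_j^{(i)}|\asymp\frac{D^{k+j}}{HX^{i+1}}.
\end{equation}

For $0\leq l\leq k$, cut $[X,2X]$ into $D^l$ equal intervals, said to be of {\it level} $l$. For a given $d$, an interval is {\it occupied} if it contains the $a$ of a solution. On an occupied interval of level $l\geq 1$ we have $\|u_l\|\ll1/H$ throughout, while $u_l$ varies by $\asymp D/H\gg1$ on an interval of level $l-1$. So only a proportion $O(1/H)$ of the $D$ children of any interval are occupied. This proves (i). As the gaps of $\N^{\frac1\gamma}$ are $\gg H$, it also gives
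\begin{equation}\label{crude}
\cN\ll DX\cdot H^{-k}(H^{-1}+t).
\end{equation}

For (ii), it suffices to prove $\cN\ll X^{\gamma-\eta}$ when $D^{2k}>C_0X$, where $C_0$ is large and $\eta$ is small. We gain further factors $1/H$ from the functions $v_j$.

\subsection*{Pairing the conditions}
Let $r\geq0$ be least with $D^{k+r+1}>C_0X$. Then $r\leq k-1$. Put $s_0=D^{k+r}/X$. We have $|v_{r+1}|\asymp s_0D/H>C_0/H$, so for large $C_0$ the integer near $v_{r+1}$ is non-zero at any solution. We may therefore assume
\begin{equation}\label{s0}
H/D\ll s_0\ll1.
\end{equation}
If $r\geq1$, then also $t\ll1/D\ll1/H$.

A {\it cell} is a rectangle $J\times[d,d+1]$ with $J$ of level $1$; it is occupied if $J$ is occupied for $d$. For $(x,y)$ in a cell, put
$$
s=y^{k+r}/x\asymp s_0,\qquad z=\gamma yx^{-\delta}\asymp D/H.
$$
Both change by factors $1+O(1/D)$ across the cell. By the mean value theorem, for all $a\in J$ and all $(x,y)$ in the cell,
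\begin{gather}
u_1(a)=z+O(1/H),\qquad v_{r+1}(a)=z\sigma_1(s)+O(1/H),\label{level1}\\
v_{r+l}'(a)/u_l'(a)=\sigma_l(s)+O(1/D)\qquad(2\leq l\leq k-r).\label{levell}
\end{gather}
Here, if $r\geq1$, then $\sigma_1(s)=-\delta s$ and $\sigma_l(s)=-(1+\delta)s$ for $l\geq2$. If $r=0$, then with $\rho_i=(1+is)^{-\delta}$,
$$
\sigma_1=\rho_1-1,\qquad\sigma_l=(1+s)^{-1-\delta}-1\quad(2\leq l<k),\qquad\sigma_k=\frac{\rho_2-2\rho_1+1}{\rho_1-1}.
$$
Each $\sigma_l$ has a simple zero at $s=0$, and $s\ll\xi$ when $r=0$. So in all cases $|\sigma_l|\asymp s_0$ and $|\sigma_l'|\asymp1$. When $r=0$ we also have, for $i=0,1,2$,
\begin{equation}\label{triple}
u_1(a+id^k)=z\rho_i+O(1/H),\qquad(a+id^k)^{-\delta}=x^{-\delta}\big(\rho_i+O(1/D)\big).
\end{equation}
The map $(x,y)\mapsto(s,z)$ is linear in logarithmic coordinates, with determinant $\pm(1-(k+r)\delta)$. If this is non-zero, the map sends the uniform measure on $[X,2X]\times[D,2D]$ to a measure of bounded relative density on a rectangle $s\asymp s_0$, $z\asymp D/H$.

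We claim first that $\cN\ll DX/H^3$. For $r\geq1$ this follows from (\ref{crude}). For $r=0$ the determinant is non-zero. So $(z,z\sigma_1(s))$ has bounded relative density on a rectangle with sides $\asymp D/H$ and $\asymp s_0D/H$, both of which are $\gg1$. By (\ref{level1}), only $O(D^2/H^2)$ cells are occupied, and each contains $O(X/(DH))$ solutions. This proves the claim. Hence we may assume
\begin{equation}\label{Dlarge}
D\geq H^2X^{-\eta}.
\end{equation}
As $D^{k+r}\ll X$, we now have $(k+r)\delta<1$ in all cases.

\subsection*{Equidistribution at each level}
For $\vec\sigma\in\R^n$, let
$$
R(\vec\sigma)=|\{\vec h\in\Z^n:\ |h_i|\leq H,\ |\vec h\cdot\vec\sigma|\leq H/D\}|.
$$
For any real $b_i$, in any interval of length $\asymp D/H$, the proportion of $z$ with $\|b_i+z\sigma_i\|\ll1/H$ for all $i$ is
\begin{equation}\label{linear}
O\big(R(\vec\sigma)/H^n\big).
\end{equation}
To see this, majorize each condition by $O(1)$ shifted Fej\'er kernels, and majorize the interval by a function with Fourier transform supported on $[-H/D,H/D]$.

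Write $R_l=R(1,\sigma_l(s))$ and, when $r=0$, $R^*=R(1,\rho_1,\rho_2)$. We use (\ref{linear}) in three ways.

(a) Let $2\leq l\leq k-r$. Take an interval of level $l-1$ inside $J$, and any $s$ arising from the cell. By (\ref{derivatives}) and (\ref{levell}), on this interval $(u_l,v_{r+l})$ is within $O(1/H)$ of a linear function, which traces a segment of direction $(1,\sigma_l(s))$ and length $\asymp D/H$. Both functions vary by $O(1/H)$ on each child. So the proportion of occupied children is $O(R_l/H^2)$.

(b) Let $r=0$. Take an interval of length $\asymp D$ inside $J$. By (\ref{triple}), the same linearization applies to $a^\gamma,(a+d^k)^\gamma,(a+2d^k)^\gamma$, with direction $(1,\rho_1,\rho_2)$. These functions vary by $O(1/H)$ on unit intervals. So a proportion $O(R^*/H^3)$ of the integers in the interval give solutions. The same holds for intervals of level $k-1$, whose length is at least $D$.

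(c) For fixed $s$, by (\ref{level1}), the proportion of $z$ for which $(x,y)$ lies in an occupied cell is $O(R_1/H^2)$. If $r=0$, it is also $O(R^*/H^3)$ by (\ref{triple}).

Bound the number of solutions in each cell by (a), (b) and the proof of (\ref{crude}). Then integrate over the cells, and use (c) for the integral over $z$. We get
\begin{equation}\label{master}
\cN\ll DX\cdot\E_{s\asymp s_0}\cW(s),
\end{equation}
where $\cW(s)$ is the least of the quantities
\begin{gather}
H^{-k}(H^{-1}+t)\prod_{l=1}^{k-r}\frac{R_l}H,\label{WA}\\
\frac{R_l}{H^2}\Big(\frac1H+\frac{D^l}X\Big)\qquad(1\leq l\leq k-r),\label{WB}\\
\min\Big(\frac{R_1}{H^2},\frac{R^*}{H^3}\Big)\cdot\frac{R^*}{H^3}\prod_{l=2}^{k-1}\frac{R_l}{H^2}\qquad(\text{if }r=0).\label{WC}
\end{gather}
The bound (\ref{WB}) uses only level $l$ and the gaps of $\N^{\frac1\gamma}$.

\begin{lemma}\label{resonance}
For $V\geq X^{2\eta}$ we have $\E_sR_l\1_{R_l>V}\ll H^2/(DV)$. If $r=0$, then
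$$
\E_s(R^*-1)\ll t^{-1}\big(H^3D^{-1}+H^{1+o(1)}D^{-1/2}\big).
$$
\end{lemma}
\begin{proof}
By (\ref{Dlarge}), $R_l$ counts the lattice points in a symmetric convex set of area $O(X^\eta)$. If $R_l>V$, then by Pick's theorem they are collinear. So they are multiples of a vector $(p,q)$ with
$$
|q|\ll H/V,\qquad|p+q\sigma_l(s)|\ll H/(DV).
$$
By (\ref{s0}), $p$ and $q$ are non-zero and $|p|\ll|q|s_0$. Each pair allows a set of $s$ of measure $O(H/(DV|q|))$. Hence $R_l>V$ on a set of measure $O(s_0H^2/(DV^2))$. Dyadic summation gives the first assertion.

For the second, write $u=\rho_1$ and $\rho_2=g(u)$. Then $g'=2((1+s)/(1+2s))^{1+\delta}$, so $|g''|\asymp1$, and we extend $g$ to $\R$ with this property. Put $\beta=H/D$. As $s_0=t$, we have to sum, over non-zero $\vec h$ with $|h_i|\leq H$, the measure of the $u$ in a bounded interval with
$$
|h_0+h_1u+h_2g(u)|\leq\beta.
$$
If $|h_1|$ exceeds a large multiple of $|h_2|$, then $O(|h_1|)$ values of $h_0$ contribute $O(\beta/|h_1|)$ each, for a total of $O(\beta H^2)$. Otherwise let $|h_2|\asymp Q$. The measure is zero unless $\Delta(\vec h)\ll Q$, and it is always $O\big(\beta Q^{-1/2}(\Delta(\vec h)+\beta)^{-1/2}\big)$. By Lemma \ref{VV} and dyadic summation over $\Delta$, these $\vec h$ contribute $O(\beta Q^2+\beta^{1/2}Q^{1/2+o(1)})$. It remains to sum over dyadic $Q\leq H$.
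\end{proof}

\begin{proof}[Proof of Proposition \ref{count}\,{\rm(ii)}]
Recall that $X\leq H^{2k^2}$, so $D\leq H^{2k}$.

First suppose that $t\leq X^{4\eta}/H$, which includes the case $r\geq1$. Take $V=X^{5\eta}$. By (\ref{WB}) and Lemma \ref{resonance}, those $s$ with some $R_l>V$ contribute to (\ref{master})
$$
\ll DX\cdot\frac{H^2}{DV}\cdot\frac{X^{4\eta}}{H^3}=X^{\gamma-\eta}.
$$
By (\ref{WA}), the other $s$ contribute $\ll X^{\gamma+O(\eta)}D/H^{2k-r}$. If $r\geq1$, then $D\ll X^{1/(k+r)}$ and
$$
(k+r)(2k-r)=2k^2+r(k-r)>2k^2.
$$
If $r=0$, then $D=(tX)^{1/k}\leq X^{4\eta}H^{2k-1/k}$. In both cases the contribution is $O(X^{\gamma-\eta})$ for small $\eta$.

Next suppose that $t>X^{4\eta}/H$, so that $r=0$. Take $V=X^{2\eta}$. For $l<k$ we have $D^l/X\ll1/H$. So by (\ref{WB}), those $s$ with $R_l>V$ for some $l<k$ contribute $O(X^\gamma/V)$. For the other $s$ we use (\ref{WC}). Those with $R^*=1$ contribute
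$$
\ll DX\cdot V^{k-2}H^{-2k-2}\leq X^\gamma V^{k-2}/H.
$$
For the rest we have $R^*\leq2(R^*-1)$, and by Lemma \ref{resonance} they contribute
$$
\ll X^\gamma\,V^{k-1}H^{-2k}\,t^{-1}\big(H^3+H^{1+o(1)}D^{1/2}\big)\ll X^{\gamma-2\eta+o(1)}(V/H)^{k-2}.
$$
Thus $\cN\ll X^{\gamma-\eta}$ in all cases.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

Let $\cA\subseteq\cP_\gamma$ be dense. In particular $c\notin\Z$. There is $\kappa>0$ such that, for each fixed $0<\xi\leq1/4$, the set $\cA_X=\cA\cap[X,(1+\xi)X]$ satisfies
\begin{equation}\label{block}
|\cA_X|\geq\kappa\xi X^\gamma/\log X
\end{equation}
for arbitrarily large $X$.

It suffices to find, for one fixed $\xi$ and all large such $X$, a subset of $\cA_X$ with $\gg X^\gamma/\log X$ elements and no $\Pi_k(a,d)$. Indeed, the union of these subsets along a rapidly increasing sequence of $X$ is dense. The extreme terms $a$ and $a+2b$ of a progression $\Pi_k(a,d)$ in this union have their midpoint in the progression. If $a+2b\in\cA_X$, then $a+b\geq X/2$, so $a+b\in\cA_X$. Then $a\geq(1-\xi)X$, so the whole progression lies in the subset chosen from $\cA_X$.

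\subsection*{The case $\gamma<1/2$}
Since $\Pi_1(a,d)\subseteq\Pi_k(a,d)$, we may take $k=1$. Let $g(u)=(2-u^c)^\gamma$ on $U=[1/2,1]$, so that $g''<0$. With $g_0=g-g(0)$, the functions $1,u,u^2,g_0,ug_0,g_0^2$ have the distinct orders $0,1,2,c,c+1,2c$ at $u=0$. By analytic continuation they are independent on $U$, and Lemma \ref{curve} applies.

Put $\sigma=\min(c-2,1)/2$. Let $\mathcal M$ be the set of least common denominators $n\geq1/\xi$ of rational points $(u,y)$ with $u\in U$ and $|y-g(u)|\leq n^{-2-\sigma}$. By Lemma \ref{curve}, uniformly in $\xi$,
\begin{equation}\label{tail}
\sum_{n\in\mathcal M,\ n\geq Y}\frac1n\ll Y^{-\eta}\qquad(Y\geq1).
\end{equation}
Suppose that $[l_1^c]<[l_2^c]<[l_3^c]$ is a progression in $\cA_X$. Then $|l_1^c+l_3^c-2l_2^c|\leq2$. So $(u,y)=(l_1/l_2,l_3/l_2)$ satisfies $|y-g(u)|\ll l_2^{-c}$ and $1-\xi\leq u<1$. For large $X$, its least common denominator therefore lies in $\mathcal M$, and it divides $l_2$.

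Delete from $\cA_X$ every $[l^c]$ for which $l$ has a divisor $n\in\mathcal M$. No progression survives. By (\ref{tail}), the divisors $n>(\log X)^{2/\eta}$ account for $O(X^\gamma/(\log X)^2)$ deletions. By (\ref{BT}) and (\ref{tail}), the others account for $O(\xi^{1+\eta}X^\gamma/\log X)$. In view of (\ref{block}), at least half of $\cA_X$ remains if $\xi$ is small enough.

\subsection*{The case $\gamma>1/2$}
We may replace $k$ by the least integer with $\delta\geq1/(2k^2)$. Then $k\geq2$ and $\delta<1/(2(k-1)^2)\leq1/k$, so Section 6 applies. Fix $\xi$ as there. Let $W$ be a fixed integer, to be chosen below. Some residue class modulo $W$ contains a subset $\cA'\subseteq\cA_X$ with
\begin{equation}\label{class}
|\cA'|\geq\frac{\kappa\xi X^\gamma}{\phi(W)\log X}.
\end{equation}
Delete the first term $a$ of every $\Pi_k(a,d)\subseteq\cA'$. By Proposition \ref{count}\,(ii), the progressions with $d>CX^{1/(2k)}$ cause $O(X^{\gamma-\eta})$ deletions. For the others note that $W\mid d$. By Proposition \ref{count}\,(i), their first terms lie in intervals of length $\gg X^{1/2}$, whose total length is
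\begin{equation}\label{length}
\ll\frac{X^{1/(2k)}}W\cdot\frac X{H^k}\leq\frac XW.
\end{equation}

It remains to count the elements of $\cP_\gamma$ in these intervals. Let $Z$ be a small fixed power of $X$, and cut the indices $l\asymp X^\gamma$ into blocks of $[Z^8]$ consecutive integers. For $1\leq h,r\leq Z^2$, the monotone function $hcl^{c-1}/r$ has derivative $\asymp(h/r)X^{1-2\gamma}$. So it varies by $\gg1$ in total, and by at most $Z^{-5}$ on a block. Hence all but $O(X^\gamma/Z)$ indices lie in blocks throughout which $\|hcl^{c-1}/r\|\geq Z^{-5}$ for all such $h,r$.

On each of these blocks, the Kusmin-Landau inequality bounds the sums in Lemma \ref{sieve} by $O(Z^5)$. So the block gives $O(Z^8/\log X)$ primes. An interval $I$ of length $\gg X^{1/2}$ meets the values $[l^c]$ from $O(|I|/(HZ^8))$ blocks. By (\ref{length}), the total number of deletions is therefore
$$
\ll\frac{X^\gamma}{W\log X}+\frac{X^\gamma}Z+X^{\gamma-\eta},
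$$
with an implied constant independent of $W$. Choose $W$ so that $W/\phi(W)$ is sufficiently large. By (\ref{class}), at least half of $\cA'$ remains. This completes the proof of Theorem \ref{sharp}.\qed

\end{document}
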